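\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
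\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The optimality of regularity structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pathwise solution theory expresses the solution of a singular stochastic PDE as a continuous function of finitely many multilinear functionals of the noise. We determine the smallest possible degree of these functionals, over all choices of functionals and of topologies. It is $5$ for the dynamical $\Phi^4_3$ model, and $4$ for the KPZ equation and for the three-dimensional parabolic Anderson model. We also compute it for multiplicative and cubic equations throughout the subcritical regime. In each case the models of the theory of regularity structures attain it. For the first three equations, data of lower degree put no constraint on the solution: the support of the joint law is a product. For the stochastic heat equation with critical noise this holds in every degree, so that the equation has an It\^o solution but no pathwise theory of finite degree.
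\end{abstract}

\tableofcontents

\section{Introduction}

Rough paths~\cite{Lyons98}, regularity structures~\cite{Hairer14} and paracontrolled calculus~\cite{GIP} solve singular stochastic equations in two steps. One first builds a finite family of multilinear functionals of the noise, called an \emph{enhancement}. One then shows that the solution is a continuous function of this family. There is a good deal of freedom in the analytic framework. Hairer and Labb\'e~\cite{HL17} showed that the H\"older-type spaces of modelled distributions can be replaced by the whole Besov scale, and a number of recent works measure the enhancement in norms of random operators~\cite{CLO,SLO}.

The degree of the enhancement is much more rigid. The model for the dynamical $\Phi^4_3$ equation contains a quintic functional of the noise. The models for the KPZ equation and for the parabolic Anderson model in dimension three contain quartic ones~\cite{HP,HL18}. As an equation approaches criticality, the degree diverges. It is natural to ask whether this is a property of the equations or only of the spaces in which they have been solved. Could some quadratic functional, measured in a well-chosen norm, control $\Phi^4_3$? Could a different choice of spaces remove the assumption of subcriticality? The purpose of this article is to show that the answer to both questions is no.

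The classical obstruction is due to Lyons~\cite{Lyons91}, see also Sugita~\cite{Sugita}: there is no Banach space carrying Wiener measure on which L\'evy's area is continuous. It says that degree one is not enough. We are not aware of any lower bound of this kind beyond degree one. The closest results are the support theorems of Chouk and Friz~\cite{ChoukFriz} and of Hairer and Sch\"onbauer~\cite{HSch}, where oscillatory shifts of the noise move some components of a model while leaving others fixed. These results concern the components of the model itself, in their H\"older topologies. They do not exclude that some other functional of low degree detects the shifts.

We call enhancement of degree $k$ any limit in probability of polynomials of degree at most $k$ in the noise, with values in any separable metrisable topological vector space. We ask for no locality, stationarity, scaling or algebraic relation, and any renormalisation by subtraction of lower order terms is allowed. Banach-valued chaoses were proposed as a general setting for enhanced Gaussian noises by Chiusole and Friz~\cite{ChiusoleFriz}. The \emph{degree} of a solution $u$ is the smallest $k$ for which $u$ is, on a set of full measure, a continuous function of such an enhancement. Our main results, Theorems~\ref{Th:Degree}, \ref{Th:Product} and~\ref{Th:Critical}, give the following values. Here $\alpha$ denotes the regularity of the noise.

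\begin{center}
\begin{tabular}{ll}
\toprule
Equation & Degree\\
\midrule
$\Phi^4_2$ and $\Phi^4_3$ & $3$ and $5$\\
KPZ, Burgers, multiplicative heat equation ($d=1$) & $4$\\
Parabolic Anderson model, $d=2$ and $d=3$ & $2$ and $4$\\
$\partial_t u=\Delta u+\sigma(u)\xi$, \ $-2<\alpha\le -1$ & $\lfloor 2/(2+\alpha)\rfloor$\\
$\partial_t u=\Delta u-u^3+\xi$, \ $-3<\alpha\le-2$ & largest odd integer $\le 3/(3+\alpha)$\\
$\partial_t u=\Delta u+u\,\xi$, \ critical noise, It\^o solution & $\infty$\\
\bottomrule
\end{tabular}
\end{center}

In the fourth line, $\sigma$ is any smooth non-constant function and the initial condition satisfies a mild non-degeneracy condition. The upper bounds are those provided by the theory of regularity structures, and our contribution is the matching lower bounds. They follow from a criterion for general subcritical equations, Theorem~\ref{Th:General}: the degree of the model is optimal unless an explicit rational function vanishes identically.

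For the equations in the first three lines we prove much more than a lack of continuity. Let $\XX$ be an enhancement whose degree is smaller than the value in the table. Then, for all open sets $A$ and $O$,
\begin{equation}\label{Eq:TopInd}
\P(\XX\in A)>0\quad\text{and}\quad\P(u\in O)>0\qquad\Longrightarrow\qquad\P(\XX\in A,\ u\in O)>0\;.
\end{equation}
Thus quintic data determine the solution of $\Phi^4_3$ continuously, whereas knowing any quartic data to any finite precision does not rule out a single behaviour of the solution. In the last line of the table, \eqref{Eq:TopInd} holds for enhancements of all degrees.

Let us be clear about the scope of these statements. They concern polynomial enhancements. Some restriction is needed, since $u$ is a continuous function of itself, and this one leaves out the exponentials used for the sine-Gordon model. They also concern only the degree: we do not claim that each individual tree of a model is needed.

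\subsection*{The argument in a nutshell}

Take $N$ independent random signs and condition their product to be $1$. Any $N-1$ of them are still independent, an observation that goes back to Bernstein. We bias white noise in the same way. We divide space-time into small cells and, in each cell, we correlate the phases of $N$ wave packets whose frequencies add up to zero.

A polynomial of degree less than $N$ cannot see this. Its $N$-th differences vanish, so its value at the biased noise is a signed sum of its values at $2^N-1$ genuine white noises, all close to the original one. No norm enters this argument, and this is why the results hold for all topologies at once.

A polynomial of degree $N$ does see the bias. A decoupling inequality shows that, asymptotically, it is only shifted by a deterministic quantity. We compute this shift for the model and find that it adds a counterterm to the equation, with a coefficient that we can prescribe as a function of space-time. That higher cumulants of a noise produce additional counterterms was observed by Hairer and Shen~\cite{HShen}, see also~\cite{ChandraShen}. For the equations in the first three lines of the table the counterterm acts as a Cameron--Martin shift, and \eqref{Eq:TopInd} follows from the zero-one law.

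Section~\ref{Sec:Prelim} contains the definitions and the two abstract results on biased noises. In Section~\ref{Sec:Perturb} we compute the effect of a bias on a model and deduce the general criterion. Section~\ref{Sec:Optimal} treats the subcritical equations of the table, and Section~\ref{Sec:Critical} the critical one.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Enhancements}

Let $W$ be a white noise over a real separable Hilbert space $H$. We identify $W$ with the sequence of its coordinates in a fixed orthonormal basis, which is a random element of $\R^\N$. If $F$ is a measurable function defined almost everywhere, then $F(W')$ makes sense for every $W'$ whose law is absolutely continuous with respect to that of $W$. This applies to $W+h$ for $h\in H$. We write $[N]=\{1,\dots,N\}$.

\begin{definition}
Let $B$ be a separable metrisable topological vector space. A \emph{cylindrical polynomial} is a polynomial in finitely many variables $W(h_1),\dots,W(h_m)$ with coefficients in $B$. An \emph{enhancement of degree $k$} is a limit in probability of cylindrical polynomials of degree at most $k$.
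\end{definition}

\begin{definition}
Let $u=u(W)$ take values in a second countable Hausdorff space $\cU$. We let $\deg u\in\N\cup\{\infty\}$ be the smallest $k$ with the following property. There are an enhancement $\XX$ of degree $k$ with values in some space $B$, a subset $B_0\subset B$ and a continuous map $\Phi:B_0\to\cU$ such that, almost surely, $\XX\in B_0$ and $u=\Phi(\XX)$.

We say that $u$ and $\XX$ are \emph{topologically independent} if \eqref{Eq:TopInd} holds, that is, if the support of their joint law is the product of the two supports.
\end{definition}

\begin{remark}\label{Rk:TopInd}
If $u$ is not almost surely constant and is topologically independent of $\XX$, then no such $\Phi$ exists. Indeed, take disjoint open sets $O_1,O_2$ that are both charged by $u$, and write $\Phi^{-1}(O_1)=A\cap B_0$ with $A$ open. Then $\P(\XX\in A)>0$, while $\P(\XX\in A,\,u\in O_2)=0$.
\end{remark}

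\subsection{Biased noises}

\begin{definition}
Let $N\ge2$. A \emph{bias of order $N$} consists of a finite set $I$, of mutually orthogonal finite-dimensional subspaces $H_{ij}\subset H$ for $i\in I$, $j\in[N]$, and of measurable functions
\[
\rho_i:H_{i1}\times\dots\times H_{iN}\to[-1,1]\;,\qquad i\in I\;,
\]
that are odd in each of their $N$ arguments. A sequence of biases \emph{escapes} if the orthogonal projections $\pi_n$ onto the corresponding spaces $\bigoplus_{i,j}H_{ij}$ converge strongly to $0$.
\end{definition}

Given a bias, let $G_{ij}\in H_{ij}$ be the components of $W$. They are independent standard Gaussian vectors. Let $(\tilde G_{ij})$ be independent of $W$, with density $\prod_i(1+\rho_i)$ with respect to the law of $(G_{ij})$. Since the $\rho_i$ are odd, this is a probability density, and moreover:
\begin{equation}\label{Eq:Key}
\text{a subfamily of $(\tilde G_{ij})$ that omits at least one $j$ for every $i$ is standard Gaussian.}
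\end{equation}
We set $G_j=\sum_iG_{ij}$ and $\tilde G_j=\sum_i\tilde G_{ij}$, as well as
\[
W_S=W+\sum_{j\in S}(\tilde G_j-G_j)\;,\qquad S\subset[N]\;.
\]
The \emph{biased noise} is $\tilde W=W_{[N]}$. Its law has a bounded density with respect to that of $W$. By \eqref{Eq:Key}, $W_S$ is a white noise for every $S\ne[N]$. For a sequence of biases, we denote the biased noises by $W^n$.

\begin{proposition}\label{Prop:Low}
For every escaping sequence of biases of order $N$ and every enhancement $\XX$ of degree $N-1$, we have $\XX(W^n)\to\XX(W)$ in probability.
\end{proposition}

\begin{proof}
Let $S\neq[N]$. For $h\in H$ we have $\E|W^n_S(h)-W(h)|^2\le2\|\pi_nh\|^2$, so that $W^n_S\to W$ in probability in $\R^\N$. By Lusin's theorem, $\XX$ is uniformly continuous on compact sets of measure arbitrarily close to $1$. Since $W^n_S$ has the law of $W$, it follows that $\XX(W^n_S)\to\XX(W)$ in probability.

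The $N$-th differences of a polynomial of degree $N-1$ vanish. Therefore
\[
\sum_{S\subset[N]}(-1)^{|S|}\big(\XX(W^n_S)-\XX(W)\big)=0
\]
when $\XX$ is cylindrical. For fixed $n$ this identity passes to limits in probability, because all the laws involved are absolutely continuous. The terms with $S\ne[N]$ tend to $0$, hence so does the remaining one.
\end{proof}

We turn to degree $N$. Let $B$ be a Banach space and let $P$ be a limit in $L^2(\Omega;B)$ of cylindrical polynomials of degree at most $N$. Then
\[
\sD(h_1,\dots,h_N)=\sum_{S\subset[N]}(-1)^{N-|S|}P\Big(W+\sum_{j\in S}h_j\Big)
\]
is deterministic and $N$-linear. This is clear for cylindrical $P$, and it passes to the limit by the Cameron--Martin theorem. We call $\sD$ the \emph{leading form} of $P$.

\begin{proposition}\label{Prop:Top}
For such a $P$ and every escaping sequence of biases of order $N$, we have $\E\|P(W^n)-P(W)-m_n\|\to0$, where
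\begin{equation}\label{Eq:Mean}
m_n=\E P(W^n)-\E P(W)=\sum_{i\in I}\E\big[\rho_i(G_{i1},\dots,G_{iN})\,\sD(G_{i1},\dots,G_{iN})\big]\;.
\end{equation}
\end{proposition}

\begin{proof}
The main step is to prove, for every bias and every cylindrical $P$, the identity \eqref{Eq:Mean} and the bound
\begin{equation}\label{Eq:Decoupling}
\E\|P(\tilde W)-\E P(\tilde W)\|\le C_N\,\E\|P(W)\|\;,
\end{equation}
where $C_N$ depends only on $N$. We use random signs and selectors, as is customary for decoupling inequalities~\cite{dlPG}. Set $a=\E\|P(W)\|$, $W^\perp=W-\sum_jG_j$ and $\sD(G)=\sD(G_1,\dots,G_N)$.

The only monomial of degree at most $N$ that is odd in each of $N$ variables is their product. Hence
\[
\sD(G)=2^{-N}\sum_{\epsilon\in\{\pm1\}^N}\epsilon_1\cdots\epsilon_N\,P\Big(W^\perp+\sum_j\epsilon_jG_j\Big)\;,
\]
so that $\E\|\sD(G)\|\le a$. For an array $c_{ij}\in\{-1,0,1\}$, write $\sD(cG)$ for the same expression with $G_{ij}$ replaced by $c_{ij}G_{ij}$. Changing signs preserves the law, and setting some $G_{ij}$ to $0$ amounts to taking a conditional expectation. Consequently
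\begin{equation}\label{Eq:Contraction}
\E\|\sD(cG)\|\le a\;,\qquad\E\,\sD(cG)=0\;.
\end{equation}

Next, we have
\[
\sum_{S\subset[N]}(-1)^{N-|S|}P(W_S)=\sD(\tilde G_1-G_1,\dots,\tilde G_N-G_N)\;.
\]
When the right hand side is expanded, every term other than $\sD(\tilde G)$ has the law of $\sD(G)$, by \eqref{Eq:Key}. It follows that
\[
\E\|P(\tilde W)-\sD(\tilde G)\|\le2^{N+1}a\;,\qquad\E P(\tilde W)-\E P(W)=\E\,\sD(\tilde G)\;.
\]
We now expand $\sD(\tilde G)$ as a sum over $(i_1,\dots,i_N)\in I^N$ and write it as $\sum_iY_i+\sum_{k=2}^NO_k$. Here $Y_i=\sD(\tilde G_{i1},\dots,\tilde G_{iN})$, and $O_k$ collects the terms with $i_1=\dots=i_{k-1}\ne i_k$.

To bound $O_k$, take a uniformly random subset $J\subset I$ and independent signs $\epsilon_{ij}$, and set
\[
c_{i1}=\one_{i\in J}\prod_{1<j<k}\epsilon_{ij}\;,\qquad c_{ij}=\epsilon_{ij}\ \ (1<j<k)\;,\qquad c_{ik}=\one_{i\notin J}\;,\qquad c_{ij}=1\ \ (j>k)\;.
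\]
The expectation of $4\prod_jc_{i_jj}$ is the indicator function of $i_1=\dots=i_{k-1}\ne i_k$. Thus $O_k$ is the average over $c$ of $4\,\sD(c\tilde G)$. For every $i$, one of $c_{i1}$ and $c_{ik}$ vanishes. By \eqref{Eq:Key}, $\sD(c\tilde G)$ therefore has the law of $\sD(cG)$, and \eqref{Eq:Contraction} yields $\E O_k=0$ and $\E\|O_k\|\le4a$. In particular $\E\,\sD(\tilde G)=\sum_i\E Y_i$, which is \eqref{Eq:Mean}.

The $Y_i$ are independent, so symmetrisation gives $\E\|\sum_i(Y_i-\E Y_i)\|\le2\,\E\|\sum_i\epsilon_iY_i\|$ for independent signs $\epsilon_i$. The vectors $(\epsilon_i\tilde G_{i1},\tilde G_{i2},\dots,\tilde G_{iN})$ are standard Gaussian because $\rho_i$ is odd. Hence $\sum_i\epsilon_iY_i$ has the law of $\sum_i\sD(G_{i1},\dots,G_{iN})$. This is the average of $\sD(cG)$ for $c_{i1}=\prod_{j>1}\epsilon_{ij}$ and $c_{ij}=\epsilon_{ij}$, $j>1$, so its expected norm is at most $a$. This proves \eqref{Eq:Decoupling}.

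Since $\tilde W$ has a bounded density, \eqref{Eq:Mean} and \eqref{Eq:Decoupling} extend to all $P$ as in the statement. The linear maps $P\mapsto P(W^n)-P(W)-m_n$ are thus bounded in $L^1$, uniformly in $n$, and it suffices to show that they tend to $0$ on cylindrical polynomials. This holds because $W^n(h)-W(h)$ is a sum of $2N$ Gaussian variables of variance at most $\|\pi_nh\|^2$, and so tends to $0$ in every $L^p$.
\end{proof}

The following lemma is the source of all our lower bounds.

\begin{lemma}\label{Lemma:Criterion}
Let $u=u(W)$ take values in a second countable Hausdorff space.
\begin{enumerate}
\item Suppose that, for some escaping sequence of order $N$, $u(W^n)$ converges almost surely to a limit $u'$ with $\P(u'\ne u)>0$. Then $\deg u\ge N$.
\item Suppose that, for every $h$ in a dense subspace of $H$, there is an escaping sequence of order $N$ such that $u(W^n)\to u(W+h)$ almost surely. Then $u$ is topologically independent of every enhancement of degree $N-1$.
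\end{enumerate}
\end{lemma}

\begin{proof}
Let $\XX$ have degree $N-1$. By Proposition~\ref{Prop:Low} we can pass to a subsequence along which $\XX(W^n)\to\XX(W)$ almost surely. If $u=\Phi(\XX)$ with $\Phi$ continuous, absolute continuity gives $u(W^n)=\Phi(\XX(W^n))\to u(W)$. This proves the first claim.

For the second, let $\Sigma$ be the support of the law of $(\XX,u)$, and let $H_0$ be a countable dense subgroup of the given subspace. Almost surely $(\XX(W^n),u(W^n))\in\Sigma$. Since $\Sigma$ is closed, almost surely $(\XX(W),u(W+h))\in\Sigma$ for all $h\in H_0$.

Let $A$ and $O$ be as in \eqref{Eq:TopInd}. The event $E=\{u(W+h)\in O\text{ for some }h\in H_0\}$ has positive probability and is invariant under translations by $H_0$. Hence $\E[\one_E\,e^{W(h)-\|h\|^2/2}]=\P(E)$ for all $h\in H_0$. These exponentials are total in $L^2$, so $\one_E$ is constant and $\P(E)=1$. Therefore $E\cap\{\XX\in A\}$ has positive probability. This shows that the open set $A\times O$ meets $\Sigma$, so that it has positive measure.
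\end{proof}

\subsection{Regularity structures}\label{Subsec:RS}

Let $\T=\R/2\pi\Z$. We consider scalar equations on $[0,1)\times\T^d$ with the parabolic scaling. Thus $|m|$ denotes the scaled degree of a multi-index, and $\lambda\cdot p=(\lambda^2\omega,\lambda n)$ is the dilation of a frequency $p=(\omega,n)$. We set
\[
\ell(p)=\ii\omega+n\cdot n\;,\qquad\|p\|=|\ell(p)|^{1/2}\;.
\]

We allow for two types of noise. In the \emph{time-dependent} case, $W$ is a white noise on $\TT=\T^{1+d}$ and $\s=(2,1,\dots,1)$. In the \emph{time-independent} case, $W$ is a white noise on $\TT=\T^d$, $\s=(1,\dots,1)$, and all frequencies have $\omega=0$. In both cases $|\s|=\sum_a\s_a$, and the driving noise is
\[
\xi=Q*W\;,\qquad\text{of regularity}\quad\alpha=\beta-|\s|/2<0\;.
\]
Here $\beta\ge0$, and $Q$ is the kernel with Fourier transform $\|p\|^{-\beta}$, multiplied by a smooth symmetric cutoff that equals $1$ near the origin. In particular $\hat Q(p)\sim\|p\|^{-\beta}$ at infinity, and $\xi$ is white when $\beta=0$. In the time-independent case we assume that $\alpha>-2$. All kernels are taken to have small support. Periodicity in time is then no restriction, since the solution only involves $W$ on a time interval shorter than $2\pi$.

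We use the regularity structure associated in~\cite{BHZ} to a subcritical equation
\begin{equation}\label{Eq:SPDE}
\partial_tu=\Delta u+F(u,\nabla u,\xi)\;,
\end{equation}
where $F$ is affine in $\xi$. It is spanned by trees, built from $\Xi$ and the monomials $X^m$ by taking products and applying integration maps $\cI_k$, $|k|\le1$. We write $\cI=\cI_0$ and we impose $\cI_k(X^m)=0$. The homogeneity of a tree is
\[
|\tau|=[\tau]+(\alpha-\kappa)\,\#\tau\;.
\]
Here $\#\tau$ is the number of noises, and $[\tau]$ is obtained by counting $|m|$ for each factor $X^m$ and $2-|k|$ for each edge $\cI_k$. We take $\kappa>0$ generic and small. Then a tree containing a noise satisfies $|\tau|<0$ if $[\tau]+\alpha\,\#\tau\le0$, and $|\tau|\ge\kappa$ otherwise. Let $\cT_-$ be the finite set of trees of negative homogeneity that are not of the form $X^m\cI_k(\bar\tau)$, and set
\[
N=\max_{\tau\in\cT_-}\#\tau\;.
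\]
Every tree of negative homogeneity has at most $N$ noises. We assume that $N\ge2$, and that all trees of $\cT_-$ other than $\Xi$ have homogeneity larger than $-|\s|/2$.

Let $K$ be a truncation of the heat kernel as in~\cite[Sec.~5]{Hairer14}, even in space and annihilating polynomials up to a large degree. Since $(\partial_t-\Delta)K-\delta$ is smooth and compactly supported, $\hat K-1/\ell$ decays rapidly at infinity, together with its derivatives. The \emph{canonical model} of a smooth noise is multiplicative, maps $\Xi$ to the noise and $X^m$ to $(\cdot-z)^m$, and satisfies
\begin{equation}\label{Eq:Canonical}
\Pi_z\cI_k\tau=\partial^kK*\Pi_z\tau-\sum_{|m|<|\cI_k\tau|}\frac{(\cdot-z)^m}{m!}\,\big(\partial^{k+m}K*\Pi_z\tau\big)(z)\;.
\end{equation}
Let $\cB$ be the Banach space obtained by completing the smooth periodic families $(\Pi_z\tau)_{\tau\in\cT_-}$ under
\[
\|\Pi\|=\max_{\tau\in\cT_-}\ \sup_z\ \sup_{\mu\in(0,1]}\ \sup_\eta\ \mu^{-|\tau|}\,\big|\langle\Pi_z\tau,\eta^\mu_z\rangle\big|\;.
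\]
As usual, $\eta$ ranges over the functions supported in the unit ball whose $\cC^r$ norm is at most $1$, for a fixed large $r$, and $\eta^\mu_z$ is $\eta$ centred at $z$ and rescaled by $\mu$. This norm is dominated by a supremum norm over a compact set, so $\cB$ is separable.

We rely on two known results.
\begin{enumerate}
\item[(M1)] Restriction to $\cT_-$ is a homeomorphism from the periodic admissible models with restriction in $\cB$ onto a closed subset of $\cB$. Two such models that agree on the trees of $\cT_-$ with fewer than $N$ noises agree on all trees with fewer than $N$ noises. See~\cite[Prop.~3.31, Thm~5.14 and proof of Thm~10.7]{Hairer14}.
\item[(M2)] Let $\Pi^\varepsilon$ be the BPHZ model of the mollified noise $\xi_\varepsilon$. Then $\Pi^\varepsilon_z\tau$ differs from the canonical model by a polynomial in $\xi_\varepsilon$ of degree less than $\#\tau$~\cite{BHZ}. As $\varepsilon\to0$, it converges in $L^2(\Omega;\cB)$ to an admissible model $\Pi(W)$~\cite{CH,HSteele}.
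\end{enumerate}
In the time-independent case, the condition $\alpha>-2$ ensures that the trees of $\cT_-$ involve neither monomials nor derivatives in time. The convergence theorem is then applied on $\T^d$, with the kernel $\int K\,dt$.

By truncating the Fourier series of $\xi_\varepsilon$, we see that $\Pi(W)$ is a limit in $L^2(\Omega;\cB)$ of cylindrical polynomials of degree at most $N$. Proposition~\ref{Prop:Top} therefore applies to it.

\section{The perturbation theorem}\label{Sec:Perturb}

Let $b$ be the smallest value of $[\tau]$ among the trees of $\cT_-$ with $N$ noises, and let $\cT_*$ be the set of those that attain it. For a tree $\tau$, let $\tau^\circ$ be the tree obtained by erasing all its monomials, and let $m(\tau)$ be the sum of their exponents. Trees in $\cT_*$ carry no monomials.

For frequencies $p=(p_1,\dots,p_N)$ and $S\subset[N]$, write $p_S=\sum_{j\in S}p_j$. We call $p$ \emph{generic} if $p_S\ne0$ for all $S\notin\{\emptyset,[N]\}$, and \emph{resonant} if in addition $p_{[N]}=0$. Given a labelling of the noises of $\tau\in\cT_*$ by $[N]$, let $S_e$ be the set of labels above the edge $e$. It is neither empty nor equal to $[N]$, by the definition of $\cT_-$. The \emph{amplitude} of $\tau$ is
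\[
A_\tau(p)=\sum_{\text{labellings}}\ \prod_{\text{edges }e}\frac{(\ii p_{S_e})^{k_e}}{\ell(p_{S_e})}\;,
\]
where the sum has $N!$ terms and the edge $e$ is of type $\cI_{k_e}$.

\begin{theorem}\label{Th:Perturb}
Let $p$ be resonant and let $\epsilon>0$. There exist complex numbers $(a_\tau)_{\tau\in\cT_*}$ with $|a_\tau-A_\tau(p)|<\epsilon$ such that the following holds. For every complex trigonometric polynomial $c$ on $\TT$, there is an escaping sequence of biases of order $N$ for which $\Pi(W^n)\to\Pi'$ in $L^1(\Omega;\cB)$, where
\begin{equation}\label{Eq:Shift}
\big(\Pi'_z\tau-\Pi_z(W)\tau\big)(y)=
\begin{cases}
\Re\big(a_{\tau^\circ}c(y)\big)\,(y-z)^{m(\tau)}&\text{if }\tau^\circ\in\cT_*\;,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
\end{theorem}

By Proposition~\ref{Prop:Low}, every enhancement of degree $N-1$ converges to its unperturbed value along the same sequence.

\subsection{A consequence of the perturbation theorem}

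Let us record what we need from the abstract solution theory of \eqref{Eq:SPDE}. We write $\cR$ for the reconstruction operator and $\cD^\gamma$ for the space denoted by $\cD^\gamma_{\infty,\infty}$ in~\cite{HL17}. We write $F(U)$ for the lift of the right hand side. It acts pointwise on $U$ and does not depend on the model.

\begin{assumption}\label{Ass}
We have $u=\cS(\Pi(W))$, where $\cS$ is a continuous map from the support of the law of $\Pi(W)$ into a second countable Hausdorff space. Each value $\cS(\Pi)$ determines a time $T>0$ and a distribution on $(0,T)\times\T^d$. This distribution is $\cR U$, where locally $U\in\cD^\gamma$ for a fixed $\gamma>0$, and $F(U)\in\cD^\kappa$. Furthermore:
\begin{enumerate}
\item $U$ takes values in a fixed sector spanned by monomials and by trees $\cI\tau$ with $\#\tau<N$. Every tree appearing in $F(U)$ has fewer than $N$ noises or belongs to $\cT_-$.
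\item Below homogeneity $\gamma$, the difference $U-\cI F(U)$ is polynomial. Moreover $(\partial_t-\Delta)\cR U=\cR F(U)$.
\item If $U(z)$ and $U'(z)$ agree below homogeneity $\zeta$, then $\cI F(U)(z)$ and $\cI F(U')(z)$ agree at homogeneity $\zeta$.
\end{enumerate}
\end{assumption}

The last condition expresses subcriticality. We denote by $F(U)_\tau$ the coefficient of $\tau$ in $F(U)$.

\begin{theorem}\label{Th:General}
Let Assumption~\ref{Ass} hold, and let $U$ be the abstract solution for $\Pi(W)$. Then $\deg u=N$ unless, almost surely,
\begin{equation}\label{Eq:Vertex}
\sum_{\tau\in\cT_*}A_\tau(p)\,F(U)_\tau(z)=0
\end{equation}
for all resonant $p$ and all $z\in(0,T)\times\T^d$.
\end{theorem}

\begin{proof}
We have $\deg u\le N$ because $\Pi(W)$ is an enhancement of degree $N$. Suppose that \eqref{Eq:Vertex} fails with positive probability. By continuity in $p$, it does so for some deterministic $p$. We apply Theorem~\ref{Th:Perturb} with $\epsilon$ small enough and with $c$ equal to one of the constants $1$ and $\ii$. In this way we can ensure that
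\[
\Upsilon=\sum_{\tau\in\cT_*}\Re(a_\tau c)\,F(U)_\tau
\]
does not vanish identically, on an event of positive probability. Along a subsequence, $u(W^n)\to u'=\cS(\Pi')$ almost surely. By Lemma~\ref{Lemma:Criterion}, it remains to show that $u'=u$ implies $\Upsilon=0$. We mark with a prime the objects associated to $\Pi'$.

Assume that $u'=u$. By (M1), the two models coincide on the sector containing $U$ and $U'$. Hence $V=U'-U$ is locally in $\cD^\gamma$ and $\cR V=0$. Suppose that $V\ne0$, and let $\zeta<\gamma$ be the lowest homogeneity at which it does not vanish identically. By conditions 2 and 3, the component $V_\zeta$ is a homogeneous polynomial. The reconstruction bound gives $\langle\Pi_zV(z),\eta^\mu_z\rangle=O(\mu^\gamma)$, and the components above $\zeta$ contribute $o(\mu^\zeta)$. Thus $\langle\Pi_zV_\zeta(z),\eta^\mu_z\rangle=o(\mu^\zeta)$ for all $\eta$. This forces $V_\zeta(z)=0$, a contradiction.

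So $U'=U$. With $f=F(U)$, condition 2 now gives $\cR'f=\cR f$. On the other hand, if $\eta$ integrates to $1$, the reconstruction bound and \eqref{Eq:Shift} yield
\begin{equation}\label{Eq:DiffRecons}
\langle\cR'f-\cR f,\eta^\mu_z\rangle=\big\langle(\Pi'_z-\Pi_z)f(z),\eta^\mu_z\big\rangle+O(\mu^\kappa)\ \longrightarrow\ \sum_{\tau\in\cT_*}\Re\big(a_\tau c(z)\big)f_\tau(z)
\end{equation}
as $\mu\to0$, locally uniformly in $z$. Hence $\Upsilon=0$.
\end{proof}

\begin{remark}
Some exception is unavoidable, since the equation may be additive and linear, in which case the degree is $1$. We do not determine the degree in general when \eqref{Eq:Vertex} holds.
\end{remark}

\subsection{Proof of the perturbation theorem}\label{Subsec:ProofPerturb}

Let $\sD$ be the leading form of $\Pi(W)$, extended to complex arguments. By (M2) it vanishes on trees with fewer than $N$ noises. On a tree with $N$ noises and for smooth arguments, it is obtained by placing $Q*h_j$ at the noise labelled $j$ in the canonical model and summing over the labellings.

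We first evaluate $\sD$ on plane waves. For integer frequencies $q=(q_1,\dots,q_N)$, write $\sD(q)=\sD(e^{\ii q_1\cdot},\dots,e^{\ii q_N\cdot})$. Set $\tilde A_\tau(x)=A_\tau(x)\prod_j\|x_j\|^{-\beta}$ if $\tau\in\cT_*$, and $\tilde A_\tau=0$ otherwise.

We will use the following fact. Integration by parts gives
\[
\big|\langle(\cdot-z)^me^{\ii v\cdot},\eta^\mu_z\rangle\big|\lesssim\mu^{|m|}(1+\mu\|v\|)^{-|m|-1}\;.
\]
Since the trees of $\cT_-$ have strictly negative homogeneity, it follows that, in each component of $\cB$,
\begin{equation}\label{Eq:Osc}
\big\|(y-z)^me^{\ii v\cdot y}\big\|=o\big(\|v\|^{-|m|}\big)\qquad\text{as }\|v\|\to\infty\;.
\end{equation}

\begin{lemma}\label{Lemma:Waves}
Let $x=\lambda^{-1}\cdot q$ stay in a compact set of generic tuples. Then, as $\lambda\to\infty$,
\[
\lambda^{b+N\beta}\,\big(\sD(q)_z\tau\big)(y)=\tilde A_{\tau^\circ}(x)\,(y-z)^{m(\tau)}\,e^{\ii q_{[N]}\cdot y}+o(1)\;,
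\]
where the error tends to $0$ in $\cB$, uniformly in $x$.
\end{lemma}

\begin{proof}
The kernel $Q$ contributes the factor $\prod_j\hat Q(q_j)\sim\lambda^{-N\beta}\prod_j\|x_j\|^{-\beta}$, which we set aside. Fix a labelled tree $\tau\in\cT_-$ with $N$ noises, and place $e^{\ii q_j\cdot}$ at the noise $j$. Let $\bar\tau$ be a tree occurring in the recursive construction of $\tau$, and let $S$ be its set of labels. We claim that $\Pi_z\bar\tau(y)$ is a sum of a bounded number of terms
\begin{equation}\label{Eq:Terms}
C\,(y-z)^m\,e^{\ii q_J\cdot y}\,e^{\ii q_{S\setminus J}\cdot z}\;,\qquad J\subset S\;,\qquad|C|\lesssim\lambda^{|m|-[\bar\tau]}\;,
\end{equation}
with the following two properties.
\begin{enumerate}
\item If $J=\emptyset\ne S$, then $|m|<|\bar\tau|$.
\item If $J=S$, then $m\le m(\bar\tau)$. The coefficient for $m=m(\bar\tau)$ is $\prod_e(\ii q_{S_e})^{k_e}\hat K(q_{S_e})$, where the product runs over the edges of $\bar\tau$.
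\end{enumerate}
The claim holds for $\Xi$ and for monomials, and it is stable under products. Suppose that it holds for $\bar\tau$, and consider $\cI_k\bar\tau$. Here $S\notin\{\emptyset,[N]\}$. The terms with $J=\emptyset$ are polynomials in $y$, and are annihilated by $K$. For $J\ne\emptyset$, the norm $\|q_J\|$ is of order $\lambda$. Convolution with $\partial^kK$ then replaces $(y-z)^m$ by a combination of the $(y-z)^{m'}$ with $m'\le m$. The coefficients are multiples of the derivatives of order $m-m'$ of $(\ii p)^k\hat K(p)$ at $q_J$, and so are $O(\lambda^{|k|-2-|m-m'|})$. This gives the bound in \eqref{Eq:Terms} and property 2. Finally, the Taylor polynomial in \eqref{Eq:Canonical} produces terms with $J=\emptyset$ and $|m|<|\cI_k\bar\tau|$. Their coefficients obey the required bound, since a derivative $\partial^l$ of $e^{\ii q_J\cdot y}$ costs a factor $O(\lambda^{|l|})$. The claim follows.

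We apply it to $\tau$ and multiply by $\lambda^b$. There are no terms with $J=\emptyset$, because $|\tau|<0$. The terms with $J\notin\{\emptyset,[N]\}$ are $o(\lambda^{b-[\tau]})$ by \eqref{Eq:Osc}, and $[\tau]\ge b$. The terms with $J=[N]$ are $O(\lambda^{b+|m|-[\tau]})$, where $[\tau]=[\tau^\circ]+|m(\tau)|$. They tend to $0$ unless $m=m(\tau)$ and $\tau^\circ\in\cT_*$. In that case property 2 identifies the coefficient, and the sum over labellings yields $A_{\tau^\circ}(x)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Perturb}]
We assume that $N\ge3$ until the last step. Then $p_j\ne-p_k$ for all $j,k$. After a small perturbation of $p$, we can also assume that the $p_j$ are distinct.

\medskip\noindent\textit{Step 1: wave packets.} Let $\delta>0$ be small, let $L$ be a large odd integer, and set $\lambda=L/\delta$. Let $\Lambda$ be the set of integer frequencies $l$ with $|l_a|<L^{\s_a}/2$ for every coordinate $a$ of $\TT$. It has $L^{|\s|}$ elements. For $i\in\Lambda$, let $z_i\in\TT$ be the point with coordinates $2\pi i_aL^{-\s_a}$. For an integer frequency $k$, set
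\begin{equation}\label{Eq:Packet}
e^k_i(y)=\big(|\TT|\,L^{|\s|}\big)^{-1/2}\,e^{\ii k\cdot y}\sum_{l\in\Lambda}e^{\ii l\cdot(y-z_i)}\;.
\end{equation}
By unitarity of the discrete Fourier transform, $(e^k_i)_{i\in\Lambda}$ is an orthonormal basis of the functions with spectrum in $k+\Lambda$.

Choose integer frequencies $k_j$ with $\sum_jk_j=0$ and $\lambda^{-1}\cdot k_j\to p_j$, and set $e_{ij}=e^{k_j}_i$. For $\delta$ small and $L$ large, the $2N$ sets $\pm k_j+\Lambda$ are disjoint, and they consist of frequencies of norm of order $L$. The real planes
\[
H_{ij}=\{g\,e_{ij}+\bar g\,\bar e_{ij}:g\in\C\}
\]
are therefore mutually orthogonal, and they escape as $L\to\infty$. The coordinate $g$ of $G_{ij}$ is a standard complex Gaussian variable. Given complex numbers $\theta_i$ with $|\theta_i|\le1$, we define a bias by
\begin{equation}\label{Eq:Rho}
\rho_i(g_1,\dots,g_N)=\Re\Big(\theta_i\prod_{j=1}^N\frac{\bar g_j}{|g_j|}\Big)\;.
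\end{equation}
After integrating over the phases, \eqref{Eq:Mean} becomes
\begin{equation}\label{Eq:MeanPackets}
\E\Pi(\tilde W)-\E\Pi(W)=\mu_0^N\,\Re\sum_{i\in\Lambda}\theta_i\,\sD(e_{i1},\dots,e_{iN})\;,\qquad\mu_0=\E|g|\;.
\end{equation}

\medskip\noindent\textit{Step 2: the mean.} Fix an integer frequency $w$. Summing over $i$ first, we find
\begin{equation}\label{Eq:SumSites}
\sum_{i\in\Lambda}e^{\ii w\cdot z_i}\,\sD(e_{i1},\dots,e_{iN})=\frac{L^{N|\s|/2}}{|\TT|^{N/2}}\cdot\frac1{L^{(N-1)|\s|}}\sum_{\substack{l\in\Lambda^N\\ l_{[N]}\equiv w}}\sD(k+l)\;,
\end{equation}
where the congruence is modulo $L^{\s_a}$ in the coordinate $a$. The last sum has exactly $L^{(N-1)|\s|}$ terms, and Lemma~\ref{Lemma:Waves} applies to each of them. If $l_{[N]}\ne w$, then $\|l_{[N]}\|\gtrsim L$, and the term is $o(\lambda^{-b-N\beta})$ by \eqref{Eq:Osc}.

The terms with $l_{[N]}=w$ form a Riemann sum. Let $\mathcal O$ be the set of tuples $x$ with $x_{[N]}=0$ whose coordinates all lie in $[-\frac12,\frac12]$. It has positive volume $|\mathcal O|$ for the measure $dx_1\cdots dx_{N-1}$. We set
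\[
a_\tau=\frac{\prod_j\|p_j\|^\beta}{|\mathcal O|}\int_{\mathcal O}\tilde A_\tau(p+\delta\cdot x)\,dx\;,
\]
and we fix $\delta$ so small that $|a_\tau-A_\tau(p)|<\epsilon$ for all $\tau\in\cT_*$. These numbers do not depend on $w$. By linearity, every trigonometric polynomial $c$ satisfies
\begin{equation}\label{Eq:Asymptotics}
\mu_0^N\sum_{i\in\Lambda}c(z_i)\,\big(\sD(e_{i1},\dots,e_{iN})_z\tau\big)(y)=C_0L^\nu\Big(a_{\tau^\circ}\,c(y)\,(y-z)^{m(\tau)}+o(1)\Big)
\end{equation}
in $\cB$. Here $C_0>0$ depends on neither $c$ nor $L$, and
\[
\nu=N|\s|/2-N\beta-b=-(b+N\alpha)\ge0\;,
\]
because the trees of $\cT_*$ have negative homogeneity.

\medskip\noindent\textit{Step 3: choice of the bias.} We set $\theta_i=c(z_i)/(C_0L^\nu)$. If $\nu>0$, or if $\sup|c|\le C_0$, then $|\theta_i|\le1$ for large $L$. The theorem then follows from \eqref{Eq:MeanPackets}, \eqref{Eq:Asymptotics} and Proposition~\ref{Prop:Top}.

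Otherwise, choose an integer $R\ge\sup|c|/C_0$ and perform the construction for $c/R$ at $R$ scales $L_1\ll\dots\ll L_R$. The corresponding sets of frequencies are disjoint, so the union of these biases is again a bias. Their contributions to \eqref{Eq:Mean} add up, and we conclude by letting $L_1\to\infty$.

\medskip\noindent\textit{Step 4: the case $N=2$.} Now $k_2=-k_1$, and the planes $H_{i1}$ and $H_{i2}$ defined above would coincide. With $k=k_1$ and $k'=2\cdot k_1$, we use instead
\[
e_{i1}=\tfrac1{\sqrt2}\big(e^k_i+e^{k'}_i\big)\;,\qquad e_{i2}=\tfrac1{\sqrt2}\big(e^{-k}_i-e^{-k'}_i\big)\;.
\]
Together with their conjugates, these functions are orthonormal. We expand $\sD(e_{i1},e_{i2})$ into four terms and treat each as in Step 2. The two mixed terms only involve total frequencies of order $L$, so they are negligible by \eqref{Eq:Osc}. In the other two, $\tilde A_\tau(p)$ is replaced by
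\[
\tfrac12\big(\tilde A_\tau(p)-\tilde A_\tau(2\cdot p)\big)=\tfrac12\big(1-2^{-b-2\beta}\big)\tilde A_\tau(p)\;,
\]
up to an error that vanishes with $\delta$. Since $b>0$, the prefactor is positive and can be absorbed into $C_0$.
\end{proof}

\section{Optimality theorems}\label{Sec:Optimal}

We now consider the BPHZ solutions of
\begin{align}
\partial_tu&=\Delta u+\sigma(u)\,\xi\;,&&-2<\alpha\le-1\;,\label{Eq:Mult}\\
\partial_tu&=\Delta u-u^3+\xi\;,&&-3<\alpha\le-2\;.\label{Eq:Phi}
\end{align}
In \eqref{Eq:Mult}, the function $\sigma:\R\to\R$ is smooth and the noise is of either type. The value $\alpha=-3/2$ covers space-time white noise for $d=1$ and spatial white noise for $d=3$. In \eqref{Eq:Phi} the noise is time-dependent, and white noise in dimensions $2$ and $3$ corresponds to $\alpha=-2$ and $\alpha=-5/2$.

The initial condition $u_0$ is smooth and deterministic. We let $\cU$ be the space of continuous paths $u:[0,T)\to\cC^\eta(\T^d)$, where $T\le1$, and where $T<1$ only if $u$ is unbounded. Convergence in $\cU$ means uniform convergence on every compact subinterval of the lifetime of the limit. Here $\cC^\eta$ is the closure of the smooth functions in the H\"older norm. We take $\eta>0$ small for \eqref{Eq:Mult}, and $\eta\in(-\frac23,-\frac12)$ for \eqref{Eq:Phi} with white noise. For the other noises in \eqref{Eq:Phi} we use the solution constructed in~\cite{BCCH}. It consists of an explicit stationary part and of a remainder started from $u_0$, and $\cU$ records both.

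\begin{theorem}\label{Th:Degree}
\begin{enumerate}
\item Let $u$ solve \eqref{Eq:Mult} and let $N=\lfloor2/(2+\alpha)\rfloor$. Set $\Sigma_N=\sigma(\sigma')^{N-1}$ if the noise is time-dependent, and $\Sigma_N=(\sigma^2(\sigma')^{N-2})'$ otherwise. If $\Sigma_N\circ u_0$ does not vanish identically, then $\deg u=N$. Such initial conditions exist for every non-constant $\sigma$.
\item Let $u$ solve \eqref{Eq:Phi}. Then $\deg u$ is the largest odd integer $N\le3/(3+\alpha)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Th:Product}
Let $u$ solve either \eqref{Eq:Mult} with $\sigma(u)=u$, or \eqref{Eq:Phi} with white noise in dimension $2$ or $3$. Let $N$ be as in Theorem~\ref{Th:Degree}. Then $u$ is topologically independent of every enhancement of degree $N-1$.
\end{theorem}

\subsection{A consequence of the optimality theorems}

Nothing is gained by asking for less than the whole solution.

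\begin{corollary}
Let $u$ be as in Theorem~\ref{Th:Product}. Let $\Psi$ be a map with values in a separable metric space, defined and continuous on a set that contains $u$ almost surely. Then $\Psi(u)$ is topologically independent of every enhancement of degree $N-1$. If it is not almost surely constant, its degree is exactly $N$.
\end{corollary}

\begin{proof}
The preimage of an open set under $\Psi$ is relatively open, so \eqref{Eq:TopInd} carries over. We conclude with Remark~\ref{Rk:TopInd} and the bound $\deg\Psi(u)\le\deg u\le N$.
\end{proof}

For instance, take $d=1$, space-time white noise, $\sigma(u)=u$ and $u_0>0$. Then $u$ is the It\^o solution up to a deterministic factor $e^{Ct}$~\cite{HP}, and it is positive~\cite{Mueller}. The corollary applies to the Cole--Hopf solution $\log u$ of the KPZ equation and to the solution $\partial_x\log u$ of the stochastic Burgers equation. Both have degree $4$, and so does the KPZ height at a single point with $t>0$.

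\subsection{Proof of the optimality theorems}

The abstract fixed point problems, the continuity of their solutions in the model, and the form of the renormalised equations are taken from~\cite[Secs~7 and~9]{Hairer14} and~\cite{BCCH}. For \eqref{Eq:Phi} with white noise, continuity requires that the norm of $K*\xi$ in $\cC(\T;\cC^\eta)$ be added to the norm of the component $\Xi$ of $\cB$, see~\cite[Sec.~9.4]{Hairer14}. Property (M2) remains true for this norm, and Section~\ref{Sec:Perturb} is unaffected because $\sD$ vanishes on that component.

\begin{proof}[Proof of Theorem~\ref{Th:Degree}]
\textit{Step 1: the trees.} For \eqref{Eq:Mult}, a tree with $k$ noises has at least $k-1$ edges, so that $[\tau]+\alpha k\ge k(2+\alpha)-2$. Equality holds exactly when every vertex carries a noise and there are no monomials. Hence the integer $N$ of Section~\ref{Subsec:RS} is $\lfloor2/(2+\alpha)\rfloor$, and $\cT_*$ is the set of all rooted trees with $N$ vertices.

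For \eqref{Eq:Phi}, set $s=3+\alpha\in(0,1]$. Consider a tree with $k$ noises and $n$ other vertices. The noises are its leaves, and each other vertex has at most three children. The number of edges is $n+k-1=3n-j$ for some $j\ge0$. Thus $k+j$ is odd, and
\[
[\tau]+\alpha k=ks+j-3+|m(\tau)|\;.
\]
Let $N$ be the largest odd integer not exceeding $3/s$, and suppose that $|\tau|<0$. If $k$ is odd, then $k\le N$. If $k$ is even, then $j\ge1$ and $k\le2/s\le3/s-1<N+1$. So $N$ is again the integer of Section~\ref{Subsec:RS}, and $\cT_*$ consists of the ternary trees with $N$ leaves.

In both cases, $[\tau]+\alpha\,\#\tau>\alpha\ge-|\s|/2$ for all trees other than $\Xi$, as required for (M2).

\medskip\noindent\textit{Step 2: Assumption~\ref{Ass}.} We take $\gamma=\kappa-|\Xi|$ for \eqref{Eq:Mult} and $\gamma=\kappa-2|\cI\Xi|$ for \eqref{Eq:Phi}. Then $\gamma\in(0,2)$ and $F(U)\in\cD^\kappa$ locally. If $|\cI\tau|<\gamma$, the tree $\Xi\,\cI\tau$, respectively $(\cI\Xi)^2\,\cI\tau$, has homogeneity less than $\kappa$. Its homogeneity is therefore negative, so that $\#\tau<N$. The trees with a noise that appear in $F(U)$ have negative homogeneity, and those of the form $X^m\cI\tau$ come from $U$. This gives condition 1. Condition 2 follows from the fixed point problem. Condition 3 holds because $U\mapsto\cI F(U)$ raises the homogeneity of a difference by $2+|\Xi|>0$, respectively by $2+2|\cI\Xi|>0$.

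\medskip\noindent\textit{Step 3: the cubic equation.} Every $\tau\in\cT_*$ has $(N-1)/2$ inner vertices. By induction on the tree, $F(U)_\tau$ is $(-1)^{(N-1)/2}$ times a positive constant. If $p$ is resonant with vanishing time components, then every $A_\tau(p)$ is positive. Hence \eqref{Eq:Vertex} fails, and Theorem~\ref{Th:General} gives the second claim.

\medskip\noindent\textit{Step 4: the multiplicative equation.} Taylor's formula and an induction on the tree give $F(U)_\tau=|\mathrm{Aut}\,\tau|^{-1}\prod_v\sigma^{(d_v)}(u)$ for $\tau\in\cT_*$, where $d_v$ is the number of children of the vertex $v$. The left hand side of \eqref{Eq:Vertex} therefore equals
\begin{equation}\label{Eq:SumTrees}
\sum_{\mathfrak t}\ \prod_{v=1}^N\sigma^{(d_v)}\big(u(z)\big)\ \prod_{e\in\mathfrak t}\frac1{\ell(p_{S_e})}\;,
\end{equation}
where $\mathfrak t$ runs over the rooted trees with vertex set $[N]$. Suppose that this vanishes for all resonant $p$. We will show that $\Sigma_N(u(z))=0$. Since $u$ is continuous at time $0$, Theorem~\ref{Th:General} then gives the first claim.

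We use the variables $q_j=p_1+\dots+p_j$, $j<N$. The expression \eqref{Eq:SumTrees} is rational in them, so it also vanishes for complex values. For $S\notin\{\emptyset,[N]\}$ we have
\[
p_S=\sum_{j<N}\epsilon_jq_j\;,\qquad\epsilon_j=\one_{j\in S}-\one_{j+1\in S}\;.
\]
At least two of the $\epsilon_j$ are non-zero, unless $S$ is an initial segment $[j]$ or the complement of one. We multiply \eqref{Eq:SumTrees} by $\prod_j\ell(q_j)$ and evaluate it at a complex point where all the $\ell(q_j)$ vanish.

In the time-dependent case, take $q_j=(\ii|n_j|^2,n_j)$ with $n_j\in\R^d$. Then
\[
\ell(p_S)=\Big|\sum_j\epsilon_jn_j\Big|^2-\sum_j\epsilon_j|n_j|^2\;.
\]
For generic $n_j$, this vanishes only if $S$ is an initial segment. The $N-1$ sets $S_e$ of a tree are distinct. Hence every term is regular at this point, and it vanishes unless these sets are $[1],\dots,[N-1]$. The only such tree is the path $1,2,\dots,N$ rooted at $N$. Its coefficient is $\sigma(\sigma')^{N-1}=\Sigma_N$.

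In the time-independent case, take $q_j\in\C^d$ with $q_j\cdot q_j=0$. If $N\ge3$, then $\alpha\le-4/3$ and so $d\ge3$. The null cone is then irreducible, and so is its $(N-1)$-fold product. If two of the $\epsilon_j$ are non-zero, then $\ell(p_S)$ does not vanish identically on this product: take two non-orthogonal null vectors and set the others to $0$. At a generic point, $\ell(p_S)$ therefore vanishes only for initial segments and their complements. The same is trivially true when $N=2$. Distinct edges of a tree split $[N]$ in distinct ways, and these splittings determine the tree up to the choice of its root. So the surviving terms are those of the path $1,2,\dots,N$ with an arbitrary root. Their coefficients add up to
\[
2\sigma(\sigma')^{N-1}+(N-2)\sigma^2(\sigma')^{N-3}\sigma''=\Sigma_N\;.
\]

It remains to see that $\Sigma_N\equiv0$ forces $\sigma$ to be constant. This is clear in the time-dependent case, and also when $N=2$. Otherwise, $\sigma^2(\sigma')^{N-2}$ is constant. If this constant is zero, then $\sigma\sigma'\equiv0$ and we are done. If not, then $\sigma$ and $\sigma'$ never vanish, and $|\sigma|^{N/(N-2)}$ is a positive non-constant affine function on $\R$. This is impossible.
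\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Product}]
Let $h$ be a real trigonometric polynomial on $\TT$, and set $\bar h=Q*h$. Write $\psi(U)=\cR U$ for the linear equation and $\psi(U)=1$ for the cubic one. In both cases, the coefficients $F(U)_\tau$ for $\tau\in\cT_*$ are multiples of $\psi(U)$ by non-zero constants of the same sign. We apply Theorem~\ref{Th:Perturb} with $\epsilon$ small and with a resonant $p$ whose time components vanish. Then $\sum_\tau a_\tau F(U)_\tau=a\,\psi(U)$ for a constant $a\ne0$, and we take $c=\bar h/a$. Along a subsequence, $u(W^n)\to\cS(\Pi')$ almost surely. By Lemma~\ref{Lemma:Criterion}, it suffices to show that
\begin{equation}\label{Eq:IsShift}
\cS(\Pi')=u(W+h)\qquad\text{almost surely.}
\end{equation}

Let $U'$ be the abstract solution for $\Pi'$, and let $f=\one_{t>0}F(U')$. For the cubic equation we leave out of $f$ the term $\Xi$, whose contribution is the same for both models. The maps $\Gamma$ of the two models agree on the sector containing $U'$, and they are multiplicative. So $f$ is a modelled distribution for both models. By \eqref{Eq:DiffRecons},
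\[
\cR'f-\cR f=\one_{t>0}\,\bar h\,\psi(U')
\]
away from $t=0$. Both sides have regularity better than $-2$, so the identity holds across $t=0$ as well, see~\cite[Prop.~6.9]{Hairer14}.

The abstract convolution of $f$ with $K$ is the sum of $\cI f$, which does not depend on the model, and of a polynomial. For $|k|<\gamma$, the coefficient of $X^k/k!$ in this polynomial is
\[
\Big\langle\cR f-\sum_{|\tau|\le|k|-2}f_\tau(z)\,\Pi_z\tau\,,\ \partial^kK(z-\cdot)\Big\rangle\;,
\]
see for instance~\cite[Sec.~5]{HL17}. The trees in this sum satisfy $|\cI\tau|<\gamma$, so the two models agree on them. The smooth part of the heat kernel acts on $\cR f$ only. Replacing $\Pi$ by $\Pi'$ in the fixed point problem therefore has the same effect as adding $\bar h\,\psi(U')\one$ to $F(U')$. In other words,
\[
\cS(\Pi')=\cS^{\bar h}(\Pi(W))\;,
\]
where $\cS^{\bar h}$ is the solution map for the right hand side $F(U)+\bar h\,\psi(U)\one$. This map is jointly continuous in the model and in the smooth function $\bar h$.

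The additional term is annihilated by $\cI$. It therefore changes neither the algebraic form of $U$ nor the counterterms of the renormalised equation. Let $\bar h_\varepsilon$ be the mollification of $\bar h$. Then $\cS^{\bar h_\varepsilon}(\Pi^\varepsilon(W))$ and $\cS(\Pi^\varepsilon(W+h))$ solve the same classical equation, namely the renormalised equation driven by $\xi_\varepsilon+\bar h_\varepsilon$. Hence they coincide. Letting $\varepsilon\to0$, and using the Cameron--Martin theorem for the second of them, we obtain \eqref{Eq:IsShift}.
\end{proof}

\section{The critical case}\label{Sec:Critical}

The degree of \eqref{Eq:Mult} diverges as $\alpha\downarrow-2$. At the endpoint the theory of regularity structures no longer applies, but It\^o calculus still does if the noise is white in time and slightly damped. We show that no enhancement of finite degree can then replace it.

In this section $W$ is a white noise on $[0,1]\times\T^d$. Let $q:[0,\infty)\to(0,\infty)$ be non-increasing, with $q(2x)\gtrsim q(x)$, and write $q(n)=q(|n|)$ for $n\in\Z^d$. We set $\xi=QW$, where $Q$ is now the spatial Fourier multiplier with symbol $q$. We assume that
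\begin{equation}\label{Eq:Dalang}
\sum_{n\in\Z^d}\frac{q(n)^2}{(1+|n|)^2}<\infty\;,\qquad\sum_{n\in\Z^d}\frac{q(n)^2}{(1+|n|)^{2-\epsilon}}=\infty\quad\text{for all }\epsilon>0\;.
\end{equation}
The first condition is Dalang's~\cite{Dalang}, and the second says that the equation is not subcritical. An example is $q(x)=(1+x)^{1-d/2}/\log(2+x)$ in any dimension $d\ge2$.

\begin{theorem}\label{Th:Critical}
Assume \eqref{Eq:Dalang}. Let $u\in L^2([0,1]\times\T^d)$ be the It\^o solution of $\partial_tu=\Delta u+u\,\xi$, with a continuous initial condition $u_0\not\equiv0$. Then $u$ is topologically independent of every enhancement, of any degree. In particular $\deg u=\infty$.
\end{theorem}

Before the proof, we recall the Feynman--Kac representation. Fix $(t,x)$, and let $B,B'$ be independent Brownian motions with generator $\Delta$ started at $x$. Set
\[
\varphi(s,y)=\one_{s<t}\,(2\pi)^{-d}\sum_{|n|\le M}q(n)\,e^{\ii n\cdot(y-B_{t-s})}\;,
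\]
and define $\varphi'$ from $B'$ in the same way. The solution driven by the frequencies $|n|\le M$ of the noise is
\begin{equation}\label{Eq:FK}
u_M(t,x)=\E_B\big[u_0(B_t)\,e^{W(\varphi)-\|\varphi\|^2/2}\big]\;.
\end{equation}
Expanding in Fourier series and ordering the times, we get for every $A>0$
\[
\frac{\E\langle\varphi,\varphi'\rangle^k}{k!}\le e^A\Big(\sup_m\sum_n\frac{q(n)^2}{A+|n+m|^2}\Big)^k\le e^A\Big(2\sum_n\frac{q(n)^2}{A+|n|^2}\Big)^k\;.
\]
For the second bound, we split the sum according to whether $|n+m|\ge|n|$ and use that $q$ is non-increasing. The last sum tends to $0$ as $A\to\infty$. Consequently
\begin{equation}\label{Eq:ExpMoment}
\sup_{M,t,x}\E\,e^{2\langle\varphi,\varphi'\rangle}<\infty\;.
\end{equation}
In particular $u_M(t,x)$ is a martingale in $M$ that is bounded in $L^2$. Its limit is the It\^o solution $u(t,x)$.

\begin{proof}[Proof of Theorem~\ref{Th:Critical}]
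Fix $N\ge3$. Let $h$ be a real trigonometric polynomial in space whose coefficients are smooth in time, and set $c=Qh$. We will construct an escaping sequence of biases of order $N$ such that $u(W^n)\to u(W+h)$. The theorem then follows from Lemma~\ref{Lemma:Criterion} and Remark~\ref{Rk:TopInd}, since $u$ has a non-zero component in the first chaos.

\medskip\noindent\textit{Step 1: the bias.} Set $r_L=L^{d/2-1}q(L)$. By \eqref{Eq:Dalang} we have $r_L\to0$, and there is a sequence of odd integers $L$ along which $L^2r_L^N\to\infty$. We work along this sequence.

We use the packets \eqref{Eq:Packet} on $\TT=\T^d$. The base frequencies are $k_j=jNL\,(1,0,\dots,0)$ for $j<N$, and $k_N=-\sum_{j<N}k_j$. For $l\in\Lambda^N$, write $n_j=k_j+l_j$. The sets $\pm k_j+\Lambda$ are disjoint, and $|n_S|\ge L$ for all $S\notin\{\emptyset,[N]\}$. We divide $[0,1)$ into the intervals $J_m=[mL^{-2},(m+1)L^{-2})$ and set
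\[
e_{mij}(s,y)=L\,\one_{J_m}(s)\,e^{k_j}_i(y)\;.
\]
The bias is indexed by the pairs $(m,i)$. It is given by \eqref{Eq:Rho} with
\[
\theta_{mi}=c(mL^{-2},z_i)/Z_L(0)\;.
\]
The normalisation is defined, for $w\in\Z^d$, by
\[
Z_L(w)=C_L\sum_{l\in\Lambda^N:\ l_{[N]}=w}\eta(n)\prod_jq(n_j)\;,\qquad C_L=\mu_0^N(2\pi)^{-dN/2}L^{2-N+d-dN/2}\;,
\]
where
\[
\eta(n)=\E\prod_{j=1}^NL^2\int_0^{L^{-2}}e^{\ii n_j\cdot(B_s-B_0)}\,ds\;.
\]
The number $\eta(n)$ is an average of characteristic functions of centred Gaussian variables of bounded variance. It is therefore real and bounded below by a positive constant. Since $q(n_j)$ is comparable to $q(L)$, the number $Z_L(0)$ is of order $L^2r_L^N$. In particular $|\theta_{mi}|\le1$ for large $L$.

We also have $Z_L(w)/Z_L(0)\to1$ for every fixed $w$. To see this, shift $l_N$ by $w$. This changes the range of summation by a proportion $O(1/L)$. Furthermore, $\eta$ is Lipschitz in $n/L$, and $q$ has total variation $O(q(L))$ along each coordinate line of the relevant box.

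\medskip\noindent\textit{Step 2: the Laplace transform.} Denote the biased noise by $W^L$. For real $\phi\in L^2$, set $\phi_{mij}=\int\phi\,e_{mij}$. The finite-dimensional Cameron--Martin formula gives
\[
\E\,e^{W^L(\phi)-\|\phi\|^2/2}=R_L(\phi):=\prod_{m,i}\Big(1+\Re\Big(\theta_{mi}\prod_j\mu(\phi_{mij})\Big)\Big)\;,
\]
where
\[
\mu(a)=\E\frac{g+a}{|g+a|}=\mu_0\,a\,\big(1+O(|a|^2)\big)\;.
\]
We take $\phi=\varphi$ or $\phi=\varphi+\varphi'$, with $M$ so large that $R_L(\phi)$ does not depend on it. Parseval's identity yields $\sum_i|\phi_{mij}|^2\lesssim r_L^2$ for all $m$ and $j$, and hence
\[
\sum_{m,i}|\theta_{mi}|\prod_j|\phi_{mij}|\lesssim\frac{L^2r_L^N}{Z_L(0)}\lesssim1\;.
\]
Since $r_L\to0$, it follows that $R_L(\phi)$ is bounded and that
\begin{equation}\label{Eq:LogR}
\log R_L(\phi)=\mu_0^N\,\Re\sum_{m,i}\theta_{mi}\prod_j\phi_{mij}+o(1)\;,
\end{equation}
uniformly over $(t,x)$ and over the Brownian paths.

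\medskip\noindent\textit{Step 3: a law of large numbers.} Write $c(B)=\int_0^tc(s,B_{t-s})\,ds$, which equals $\langle\varphi,h\rangle$ for large $M$. We claim that, in probability,
\begin{equation}\label{Eq:LLN}
R_L(\varphi)\to e^{c(B)}\;,\qquad R_L(\varphi+\varphi')\to e^{c(B)+c(B')}\;.
\end{equation}
By linearity of the sum in \eqref{Eq:LogR}, it suffices to consider $c(s,y)=\chi(s)e^{\ii w\cdot y}$. Summing over $i$ as in \eqref{Eq:SumSites}, we get
\begin{equation}\label{Eq:Average}
\mu_0^N\sum_{m,i}\theta_{mi}\prod_j\varphi_{mij}=\frac{C_L}{Z_L(0)}\sum_{l\in\Lambda^N:\ l_{[N]}\equiv w}Y(n)\prod_jq(n_j)\;,
\end{equation}
where
\[
Y(n)=L^{-2}\sum_m\chi(mL^{-2})\prod_jL^2\int_{J_m\cap[0,t]}e^{\ii n_j\cdot B_{t-s}}\,ds\;.
\]
The weights of the $Y(n)$ in \eqref{Eq:Average} are positive and have a bounded sum. We can thus treat each $Y(n)$ separately, provided that the errors are uniform.

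The interval that contains $t$ contributes $O(L^{-2})$. For $J_m\subset[0,t]$, set $t_m=t-(m+1)L^{-2}$ and $v=n_{[N]}=l_{[N]}$. The product over $j$ equals $e^{\ii v\cdot B_{t_m}}\eta_m$, where $\eta_m$ only depends on the increments of $B$ on $[t_m,t_m+L^{-2}]$. Moreover $|\eta_m|\le1$ and $\E\eta_m=\eta(n)$. By orthogonality of martingale increments,
\[
Y(n)=\eta(n)\,L^{-2}\sum_{m:\,J_m\subset[0,t]}\chi(mL^{-2})\,e^{\ii v\cdot B_{t_m}}+O(1/L)\qquad\text{in }L^2\;.
\]
If $v=w$, the normalised sum is a Riemann sum for $c(B)$. Otherwise $|v|\gtrsim L$. In that case
\[
\E\,e^{\ii v\cdot(B_{t_m}-B_{t_{m'}})}=e^{-|v|^2|m-m'|/L^2}
\]
decays geometrically in $|m-m'|$, so the normalised sum is $O(1/L)$ in $L^2$. Hence \eqref{Eq:Average} equals $c(B)Z_L(w)/Z_L(0)+o(1)$, which proves the first half of \eqref{Eq:LLN}.

For the second half, we expand $\prod_j(\varphi_{mij}+\varphi'_{mij})$ according to the set $S$ of factors that come from $\varphi$. The sets $[N]$ and $\emptyset$ yield $c(B)$ and $c(B')$. Every other term has the form \eqref{Eq:Average} for the Brownian motion $(B,B')$, with total frequency $v=(n_S,n_{[N]\setminus S})$. Since $|n_S|\ge L$, it tends to $0$ by the same argument.

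\medskip\noindent\textit{Step 4: conclusion.} We omit $(t,x)$ from the notation. By \eqref{Eq:FK},
\[
\E\,u_M(W^L)^2-\E\,u_M(W+h)^2=\E\Big[u_0(B_t)\,u_0(B'_t)\,e^{\langle\varphi,\varphi'\rangle}\Big(R_L(\varphi+\varphi')-e^{c(B)+c(B')}\Big)\Big]\;.
\]
We apply the Cauchy--Schwarz inequality together with \eqref{Eq:ExpMoment}, and let $M\to\infty$. This is legitimate because $W^L$ has a bounded density, and because $u_M(W+h)$ is again a martingale bounded in $L^2$ for large $M$. By \eqref{Eq:LLN} and bounded convergence, we get
\[
\E\,u(W^L)^2\to\E\,u(W+h)^2\;.
\]

Next, let $f\in L^2([0,1]\times\T^d)$ be a trigonometric polynomial in space, and set $\mathcal E(f)=e^{W(f)-\|f\|^2/2}$. For large $L$, the function $f$ is orthogonal to all the packets, so that $W^L(f)=W(f)$. Therefore
\[
\E\big[u(W^L)\mathcal E(f)\big]=\E\big[u_0(B_t)\,e^{\langle\varphi,f\rangle}R_L(\varphi)\big]\ \longrightarrow\ \E\big[u_0(B_t)\,e^{\langle\varphi,f\rangle+c(B)}\big]=\E\big[u(W+h)\mathcal E(f)\big]\;.
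\]
The variable $u(W+h)$ belongs to the closed span of the $\mathcal E(f)$. It follows that $\E[u(W^L)u(W+h)]\to\E\,u(W+h)^2$, and hence that $u(W^L)\to u(W+h)$ in $L^2(\Omega)$ at every point $(t,x)$. The second moments are bounded uniformly in $(t,x)$ and $L$, so the convergence also holds in $L^2(\Omega\times[0,1]\times\T^d)$. Passing to an almost surely convergent subsequence completes the proof.
\end{proof}

\end{document}
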